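\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Top}{Top}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title{Exotic $\RR^4$'s as Corks for Families of Diffeomorphisms}
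\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed simply-connected smooth $4$-manifold $X$ contains an open subset $\R$, homeomorphic to $\RR^4$, whose compactly supported smoothings form the homotopy fiber of the map from smoothings of $X$ to formal smoothings of punctured $X$. Thus topologically trivial families of diffeomorphisms with any number of parameters, and the homotopies between them, localize to $\R$ unless a bundle-theoretic obstruction prevents it. In particular, the compactly supported mapping class group of $\R$ is a central extension of the whole group of exotic diffeomorphisms of $X$. The main step is a parametrized version of Quinn's smoothing theorem for $2$-handles, valid for all fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}

Exotic behavior in a closed simply-connected $4$-manifold $X$ tends to be concentrated in a topologically trivial piece. Two smooth structures differ only on a compact contractible submanifold \cite{CFHS,Mat}. Krushkal, Mukherjee, Powell and Warren \cite{KMPW} proved the analogue for finitely many diffeomorphisms, provided that each becomes isotopic to the identity after one stabilization by $S^2\times S^2$. Following a strategy of \cite{KLMM}, Shivkumar \cite{Shi} enclosed these corks in exotic $\RR^4$'s. He obtained compactly supported mapping class groups of arbitrarily large rank, and asked whether the rank can be infinite.

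These theorems localize individual mapping classes. They do not address the relations between those classes, or the higher homotopy groups of $\Diff(X)$. In this paper we localize the entire homotopy type.

Let $\Sm(M)$ be the space of smoothings of a $4$-manifold $M$. For closed $X$ it is the disjoint union of the spaces $\Homeo(X)/\Diff(X')$, where $X'$ runs over the diffeomorphism types of smoothings of $X$. Let $\Gamma(M)$ be the space of \emph{formal smoothings}, that is, of lifts of the tangent microbundle of $M$ to $BO(4)$. This is the space of sections of a bundle with fiber $\Top(4)/O(4)$. A family of smoothings supported in a ball is formally trivial outside that ball. We show that this is the only obstruction, and that one open ball serves for all families.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, simply-connected, smooth $4$-manifold, and let $V\subset X$ be a smooth closed ball. There is an open set $\R\subset X$, containing $V$ and homeomorphic to $\RR^4$, such that
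\[
\Sm_c(\R)\longrightarrow \Sm(X)\longrightarrow \Gamma(X\setminus V)
\]
is a homotopy fiber sequence. Here $\Sm_c(\R)$ consists of the smoothings that agree with the given one outside a compact subset of $\R$.

The same holds for any closed connected smooth $4$-manifold $X$ and any smooth connected $1$-handlebody $V\subset X$ with $\pi_1(V)\to\pi_1(X)$ onto. In that case $\R$ is homeomorphic to $\Int V$.
\end{theorem}

In the simply-connected case the base component of $\Sm_c(\R)$ is $B\Diff_c(\R)$, by the Alexander trick. Put $\Pi_k(X)=\pi_{k+1}(\Homeo(X),\Diff(X))$. An element of this group is a $k$-sphere of diffeomorphisms together with a topological nullhomotopy. Write $\mathcal E(X)=\ker(\pi_0\Diff(X)\to\pi_0\Homeo(X))$ for the group of exotic diffeomorphisms.

\begin{corollary}\label{cor:main}
For $X$ simply-connected, extension by the identity fits in a long exact sequence
\[
\cdots\to\pi_{k+2}\Gamma(X\setminus V)\to\pi_k\Diff_c(\R)\to\Pi_k(X)\to\pi_{k+1}\Gamma(X\setminus V)\to\cdots.
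\]
In low degrees:
\begin{enumerate}
\item $\MCG_c(\R)$ is isomorphic to the kernel of a homomorphism $\Pi_0(X)\to H^2(X;\ZZ/2)$.
\item $\MCG_c(\R)\to\mathcal E(X)$ is onto, and its kernel is central.
\item Every loop in $\Diff(X)$ that is nullhomotopic in $\Homeo(X)$ is homotopic to a loop in $\Diff_c(\R)$.
\end{enumerate}
\end{corollary}

No hypothesis on stabilizations is needed. For Ruberman's examples \cite{Rub}, part (2) gives an exotic $\RR^4$ with $\MCG_c$ of infinite rank, as requested in \cite[Question 1.4]{Shi}. By a theorem of Konno and Mallick \cite{KM}, $\R$ cannot in general be replaced by a compact locally flat ball.

Theorem~\ref{thm:main} follows from a handle smoothing theorem. Quinn \cite{Qui82}, \cite[\S8.1]{FQ} showed that a homeomorphism can be made smooth near the core of a $2$-handle, provided that the core is first moved by a topological isotopy. We prove a version with parameters, in which the new position of the core is \emph{independent of the parameter}.

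\begin{theorem}\label{thm:skeleton}
Let $(M,\sigma)$ be a smooth $4$-manifold without boundary, and let $N\subset M$ be a compact, locally flat, $4$-dimensional topological $2$-handlebody. Let $P$ be a compact polyhedron that collapses to $P_0$, and let $\{\sigma_p\}_{p\in P}$ be a family of smoothings of $M$ equal to $\sigma$ over $P_0$. Then $N$ is topologically ambient isotopic to some $N'$ with the following property. There is a family $\Psi_p$ of compactly supported homeomorphisms of $M$, equal to the identity over $P_0$, such that $\Psi_p^*\sigma_p$ is the constant family $\sigma$ near $N'$.
\end{theorem}

The content of this theorem is in the noncompact case, where a family of smoothings need not be a bundle. As in the bundle theorem of Kirby and Siebenmann \cite[Essay II]{KS}, we reduce it to an engulfing problem: a family of discs must be pushed smoothly into a thin topological neighborhood of a given disc. We join each disc to the target by a slab $D^2\times I$, and fold the disc through the slab like an accordion. Seen from either end, the accordion differs from that end by thin teeth. Away from some small wild blocks these teeth are smooth and have $1$-dimensional spines, and embeddings of $1$-handles do not detect exotic structures \cite{AS,KK}. The accordions vary wildly with the parameter, but we can make them rigid using the same result for fewer parameters.

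The slabs are constructed in Section~\ref{sec:slabs}. There we borrow from Freedman and Taylor \cite{FT} the idea of solving a smooth problem by inserting exotic pieces far from where it occurs.

Any compact family in $\Sm_c(\R)$ is supported in a locally flat topological ball. Our method does not produce a contractible support with smooth boundary, which leaves the following.

\begin{question}
For $X$ simply-connected and $k\geq1$, is every element in the image of $\pi_k\Diff_c(\R)\to\pi_k\Diff(X)$ supported in a smooth compact contractible submanifold of $X$?
\end{question}

\subsection{Notation and Conventions}
Ambient isotopies, smooth or topological, are compactly supported in the interior. We write $\D(W)$ for the group of diffeomorphisms of $W$ reached by smooth ambient isotopies. Compact families have a common compact support. We use isotopy extension with parameters in both categories \cite{EK,Sie}, and ``flat'' means locally flat.

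As in \cite[Essay V]{KS}, a $k$-simplex of $\Sm(M)$ is a smooth structure on $\Delta^k\times M$ for which the projection to $\Delta^k$ is a submersion. Families over polyhedra are given simplex by simplex. Continuous families of smooth embeddings will be made piecewise smooth in the parameter without comment, since the conditions we impose on them are open.

\section{Compressing Families of Discs}\label{sec:discs}

\subsection{Background}
A \emph{handle} $Y$ is $D^2\times\RR^2$, with coordinates $(w,s)$, equipped with a smoothing that is standard near the boundary. For $\Omega\subset\RR^2$ put $Y_\Omega=D^2\times\Omega$, and put $Y_r=\{|s|<r\}$. A \emph{region} is an open subset of $\RR^2$ that contains $0$ and is homeomorphic to $\RR^2$.

A \emph{core} of $Y$ is the image of $D^2\times0$ under a topological ambient isotopy. A \emph{tube} is the image of $Y_\Omega$ under such an isotopy, for some region $\Omega$. Every core has a neighborhood basis of tubes. Cores are usually not smooth.

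\begin{definition}
An open set $W'\subset W$ \emph{engulfs} in $W$ if, for all compact sets $C\subset\Int W$ and $C_0\subset W'$, some topological ambient isotopy of $W$ fixes $C_0$ and carries $C$ into $W'$.
\end{definition}

\begin{lemma}\label{lem:tubes}
A tube engulfs in $Y$, and in any larger tube. If $\Omega$ is a region, then a core contained in $Y_\Omega$ is the image of $D^2\times 0$ under a topological ambient isotopy of $Y_\Omega$.
\end{lemma}

\begin{proof}
To engulf with $Y_\Omega$ in $Y$, use an isotopy of the $\RR^2$ factor, cut off near $\partial D^2$. It follows that every tube $U$ engulfs in $Y$.

Now let $g_t$ be an ambient isotopy of $Y$, and let $C,C_0\subset U$ be compact, with $g_1(C)\subset U$ and $C_0$ fixed by $g_t$. Choose a homeomorphism $c$ that fixes $C\cup g_1(C)\cup C_0$ and carries the support of the isotopy into $U$. Then $cg_tc^{-1}$ is an ambient isotopy of $U$ that fixes $C_0$ and has the same final effect on $C$. This gives the other two claims.
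\end{proof}

\begin{definition}
A pair of compact sets $A'\subset A$ in a smooth $4$-manifold $W$ is \emph{slim} if it has a neighborhood basis of pairs $N'\subset N$ of compact smooth codimension zero submanifolds, with $N$ obtained from $N'$ by attaching $0$- and $1$-handles in $\Int W$.

For an open set $W'\supset A'$, a \emph{compression} of $(A,A')$ into $W'$ is a smooth ambient isotopy $g_t$ of $W$ with $g_t(A')\subset W'$ for all $t$, and $g_1(A)\subset W'$.
\end{definition}

For slim pairs, topological engulfing implies smooth engulfing with any number of parameters. This is a relative form of an observation of Arone--Szymik \cite{AS} and Knudsen--Kupers \cite{KK}.

\begin{lemma}\label{lem:slim}
Let $P$ be a compact polyhedron. For $p\in P$, let $(A_p,A'_p)$ be a slim pair in $W$, and let $W'_p\supset A'_p$ engulf in $W$. Suppose that the graphs of $A_p$ and $A'_p$ in $P\times W$ are compact and that the graph of $W'_p$ is open. Then any continuous family of compressions over a subpolyhedron, possibly empty, extends over $P$.
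\end{lemma}

\begin{proof}
Let $W'$ engulf in $W$, and let $N'\subset N$ be as in the definition, with $N'\subset W'$. We claim that the inclusion of spaces of smooth embeddings
\begin{equation}\label{eq:calc}
\Emb(N,W'\text{ rel }N')\longrightarrow\Emb(N,W\text{ rel }N')
\end{equation}
is a weak equivalence. The relative handle dimension is at most $4-3$, so embedding calculus converges on both sides \cite{GW,GK}; see \cite[\S\S2.1--2.2]{KK} for the version with boundary. It therefore suffices that $\Int W'\setminus N'\to\Int W\setminus N'$ induce weak equivalences on spaces of framed configurations. These are frame bundles over ordinary configuration spaces. The maps on ordinary configuration spaces have vanishing relative homotopy groups, by engulfing with $N'\subset C_0$. This proves the claim.

Let $\C(N,N')$ be the space of compressions. By isotopy extension it is weakly equivalent to a homotopy fiber of
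\[
\Emb(N,W')\longrightarrow\Emb(N,W)\times_{\Emb(N',W)}\Emb(N',W'),
\]
where all embeddings are the inclusion near $\partial W$. This is a map of fibrations over $\Emb(N',W')$, given on fibers by maps of the form \eqref{eq:calc}. Hence $\C(N,N')$ is weakly contractible. The space of compressions of a slim pair is a directed union of open subspaces $\C(N,N')$, so it is weakly contractible too.

Finally, consider the pairs $(p,g)$ where $g$ is a compression for the parameter $p$. They form an open subset of the product of $P$ with the space of ambient isotopies. The projection to $P$ is thus a Serre microfibration with weakly contractible fibers. By \cite[Lemma 2.2]{Wei} it is a Serre fibration, and so sections extend.
\end{proof}

\subsection{The accordion}
The main result of this section is the corresponding statement for $2$-handles.

\begin{theorem}\label{thm:compress}
Let $\Delta$ be a core of a handle $Y$, and let $k\geq0$ and $r>0$. Let $G\colon D^k\to\D(Y)$ satisfy $G_b(\Delta)\subset Y_r$ for $b\in\partial D^k$. Then every neighborhood of $\Delta$ contains a core $\Delta'$ such that $G$ is homotopic rel $\partial D^k$ to a map $G'$ with $G'_b(\Delta')\subset Y_r$ for all $b$.
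\end{theorem}

We argue by induction on $k$. The inductive hypothesis is used only through the next lemma, which gains one parameter.

\begin{lemma}\label{lem:rigid}
Assume Theorem~\ref{thm:compress} for fewer than $k$ parameters. Let $P$ be a compact polyhedron of dimension at most $k$ that collapses to $P_0$. Let $\sigma_p$ be a family of smoothings of $Y=D^2\times\RR^2$, standard near the boundary and equal to $\sigma$ over $P_0$. Then there are a core $\Delta$, a neighborhood $O$ of $\Delta$, and a family of smooth embeddings
\[
\iota_p\colon(O,\sigma)\longrightarrow(Y,\sigma_p),
\]
equal to the inclusion over $P_0$ and near $\partial\Delta$.
\end{lemma}

\begin{proof}
Lifting vector fields shows that a submersion is locally trivial near any compact subset of a fiber. We can therefore triangulate $P$ so finely that the following holds for each simplex $\tau$. For some $q\in\tau$ there is a family of smooth embeddings $\lambda_p\colon(Y_{k+2},\sigma_q)\to(Y,\sigma_p)$, $p\in\tau$, which are the identity near the boundary and move points by less than $1/4$. We may also assume that $P$ is obtained from $P_0$ by elementary simplicial expansions.

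Start with $\Delta=D^2\times0$ and the inclusions over $P_0$. We extend across one expansion at a time, maintaining the condition that $\iota_p(\Delta)\subset Y_{i+1}$ over the $i$-skeleton for each $i$.

Suppose that the expansion adds a $(j+1)$-simplex $\tau$ with free face $\tau'$, so that $j<k$. The other $j$-faces form a disc $\Lambda$. For $p\in\Lambda$ put $f_p=\lambda_p^{-1}\iota_p$, which is defined near $\Delta$. It sends $\Delta$ into $Y_{j+3/2}$, and into $Y_{j+1/2}$ when $p\in\partial\Lambda$. We regard $(Y_{j+3/2},\sigma_q)$ as a handle by a radial reparametrization.

Fix $p_1\in\Lambda$. Isotopy extension gives $G_p\in\D(Y_{j+3/2},\sigma_q)$ with $f_p=G_pf_{p_1}$ near $\Delta$. The embedding $f_{p_1}$ is topologically isotopic to the inclusion, as one sees by following a path from $p_1$ to $P_0$. So $f_{p_1}(\Delta)$ is a core of $Y$, and by Lemma~\ref{lem:tubes} it is a core of $Y_{j+3/2}$.

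Apply Theorem~\ref{thm:compress} with $j$ parameters and $r=j+1/2$. Replace $\Delta$ by the preimage under $f_{p_1}$ of the new core. We choose it in so small a neighborhood of the old $\Delta$ that all earlier embeddings are defined near it and all earlier conditions persist. The simplex $\tau$ is a homotopy from $\Lambda$ to $\tau'$ rel boundary. Thus the homotopy provided by the theorem extends $G$ over $\tau$, with $G_pf_{p_1}(\Delta)\subset Y_{j+1/2}$ on $\tau'$. Put $\iota_p=\lambda_pG_pf_{p_1}$ on $\tau$.
\end{proof}

We also need a supply of slabs that are smooth outside some blocks. The proof of the following proposition is independent of the induction, and is given in Section~\ref{sec:slabs}.

\begin{proposition}\label{prop:slabs}
Let $\Omega,\Omega'$ be regions with $\Omega\not\subset\overline{\Omega'}$. Let $U\subset Y$ be a tube, and let $G\colon D^k\to\D(Y)$ satisfy
\[
G_b(U)\subset Y_{\Omega'}\ \text{ for all } b,\qquad G_b(U)\subset Y_\Omega\ \text{ for } b\in\partial D^k.
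\]
Then there are a closed round disc $D'\subset\Int D^2$, an even integer $n$, compact sets $Q_{b,i}\subset\Int D'$ for $0\leq i<n$, and flat embeddings $e_b\colon D^2\times I\to Y$ with $e_b^{-1}(\partial Y)=\partial D^2\times I$, as follows. Write $I_i=[i/n,(i+1)/n]$.
\begin{enumerate}
\item $e_b=F_be_0$ for a continuous family of homeomorphisms $F_b$, compactly supported in $\Int Y$, with $F_0$ the identity. The disc $e_b(D^2\times0)$ is a core contained in $G_b(U)$.
\item $e_b$ sends $D^2\times1$ and $(D^2\setminus\Int D')\times I$ into $Y_\Omega$. For $b\in\partial D^k$ its whole image lies in $Y_\Omega$.
\item Each $Q_{b,i}$ has connected complement in $D^2$, and the graph of $b\mapsto Q_{b,i}$ is compact. The \emph{block} $Q_{b,i}\times I_i$ is sent by $e_b$ into $G_b(U)\cap Y_\Omega$.
\item $e_b$ is a smooth embedding near each point of $(D^2\setminus Q_{b,i})\times I_i$.
\end{enumerate}
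\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Assume the theorem for fewer than $k$ parameters; for $k=0$ this is vacuous. There are four steps.

\emph{Step 1: making the target protrude.}
It suffices to prove the theorem with $Y_r$ replaced by $Y_\Omega$, under the extra hypothesis that every $G_b(\Delta)$ lies in $Y_{\Omega'}$, where $\Omega,\Omega'$ are regions and $\Omega\not\subset\overline{\Omega'}$.

Indeed, choose $r_0<r$ with $G_b(\Delta)\subset Y_{r_0}$ for $b\in\partial D^k$. Let $\Sigma$ be the open $r_0$-neighborhood of a ray starting at $0\in\RR^2$. Apply the special case first with $\Omega=\Sigma$ and $\Omega'$ a large disc, keeping the new core so close to $\Delta$ that the boundary family stays in $Y_{r_0}$. Then apply it with $\Omega=\{|s|<r\}$ and $\Omega'=\Sigma$.

In the special case, choose a tube $U\supset\Delta$ inside the prescribed neighborhood, small enough that Proposition~\ref{prop:slabs} applies.

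\emph{Step 2: two views of one disc.}
Choose a small disc $d\subset\Int D^2$ that meets $D'$ in an arc of $\partial D'$. Define the comb
\[
T=(d\times I)\cup\bigcup_{i\text{ odd}}D'\times I_i.
\]
This is a $3$-ball meeting $D^2\times0$ in $d\times0$. Pushing $D^2\times0$ across $T$ gives a disc $\Theta$, the \emph{accordion}. It lies in both of the sets
\[
T^-=(D^2\times0)\cup T,\qquad T^+=(D^2\times1)\cup\overline{(D^2\times I)\setminus T}.
\]
We distinguish the subsets
\begin{align*}
K_b^-&=(D^2\times0)\cup\bigcup_{i\text{ odd}}Q_{b,i}\times I_i,\\
K_b^+&=(D^2\times1)\cup\bigl(\,\overline{D^2\setminus(D'\cup d)}\times I\bigr)\cup\bigcup_{i\text{ even}}Q_{b,i}\times I_i.
\end{align*}
By the proposition, $e_b(K_b^-)\subset G_b(U)$ and $e_b(K_b^+)\subset Y_\Omega$.

We claim that both pairs $(e_b(T^\pm),e_b(K_b^\pm))$ are slim. Fix $b$. Since $Q_{b,i}$ has connected complement, it has arbitrarily small neighborhoods $Q_i'\subset\Int D'$ that are finite disjoint unions of smooth discs. Enlarge the blocks to $Q_i'\times I_i$, and put $S_i=D'\setminus\Int Q_i'$. What remains of $T^\pm$ is embedded smoothly by $e_b$, and consists of the following pieces.
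\begin{itemize}
\item In $T^-$ there is the column $d\times I$, attached along its bottom. There are also the teeth $S_i\times I_i$ for $i$ odd, attached along $(\partial Q_i'\cup(\partial D'\cap d))\times I_i$.
\item In $T^+$ there are the teeth $S_i\times I_i$ for $i$ even, attached along $(\partial Q_i'\cup\overline{\partial D'\setminus d})\times I_i$.
\end{itemize}
In both cases the surface $S_i$ is connected, and an arc of its boundary is left free. So $S_i$ is obtained from a collar of its attaching set without $2$-handles. Take a thin smooth neighborhood $N'$ of the enlarged $e_b(K_b^\pm)$ that meets the smooth pieces in collars. Thicken these pieces slightly in their normal direction and add them to $N'$. Only handles of index at most one are needed, which proves the claim.

Now apply Lemmas~\ref{lem:tubes} and~\ref{lem:slim}. For the $+$ pairs use the target $Y_\Omega$, starting with the constant isotopy over $\partial D^k$. For the $-$ pairs use the targets $G_b(U)$. Here we first work over $\partial D^k$ in the ambient manifold $Y_\Omega$, and then extend over $D^k$ in $Y$. We obtain smooth ambient isotopies $\alpha_{b,t}$ and $\beta_{b,t}$ with
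\[
\alpha_{b,1}e_b(\Theta)\subset G_b(U),\qquad \beta_{b,1}e_b(\Theta)\subset Y_\Omega.
\]
For $b\in\partial D^k$, the isotopy $\alpha_{b,t}$ is supported in $Y_\Omega$ and $\beta_{b,t}$ is the identity.

\emph{Step 3: making the family rigid.}
The disc $e_0(\Theta)$ is obtained by pushing a core across a flat ball, so it is a core. By property (1), $e_b(\Theta)=\Phi_b(D^2\times0)$ for a continuous family of homeomorphisms $\Phi_b$, each ambient isotopic to the identity. By compactness there is $\epsilon>0$ such that
\[
\alpha_{b,1}\Phi_b(Y_\epsilon)\subset G_b(U),\qquad \beta_{b,1}\Phi_b(Y_\epsilon)\subset Y_\Omega
\]
for all $b$. Pull the smoothing of $Y$ back by $\Phi_b$ to get a family of smoothings $\sigma_b$ of $Y_\epsilon$. Apply Lemma~\ref{lem:rigid} with $P=D^k$ and $P_0=\{0\}$. It gives a core $\Delta_0\subset Y_\epsilon$ and a family of smooth embeddings $\Phi_b\iota_b\colon(O,\sigma_0)\to Y$ of a neighborhood of $\Delta_0$, with images in $\Phi_b(Y_\epsilon)$.

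\emph{Step 4: the homotopy.}
The maps $j_b=G_b^{-1}\alpha_{b,1}\Phi_b\iota_b$ form a family of smooth embeddings of $(O,\sigma_0)$ in $U$. Isotopy extension gives $J\colon D^k\to\D(U)$, with $J_0$ the identity, such that $j_b=J_bj_0$ near $\Delta_0$. Put $\Delta'=j_0(\Delta_0)$. It is a core contained in $U$. Consider the homotopies
\[
G_b\ \simeq\ G_bJ_b\ \simeq\ \alpha_{b,1}^{-1}G_bJ_b\ \simeq\ \beta_{b,1}\alpha_{b,1}^{-1}G_bJ_b
\]
given by $J_{tb}$, $\alpha_{b,t}^{-1}$ and $\beta_{b,t}$ respectively. The last map sends $\Delta'$ to $\beta_{b,1}\Phi_b\iota_b(\Delta_0)\subset Y_\Omega$.

For $b\in\partial D^k$ the image of $\Delta'$ lies in $Y_\Omega$ throughout. During the first homotopy it stays in $G_b(U)$, the second is supported in $Y_\Omega$, and the third is constant. We have thus deformed $G$, as a map of pairs, into the subspace $\{g: g(\Delta')\subset Y_\Omega\}$ of $\D(Y)$. Such a deformation can be replaced by one rel $\partial D^k$.
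\end{proof}

In particular, Lemma~\ref{lem:rigid} now holds in all dimensions.

\section{Exotic $\RR^4$'s}\label{sec:R4}

We first pass from one handle to a handlebody, and then construct $\R$ as an increasing union.

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
Let $H$ be the union of the $0$- and $1$-handles of $N$. By \cite[Theorem 8.1]{FQ}, after an isotopy we may assume that $H$ is smooth for $\sigma$, and that the $2$-handles are smooth near their attaching regions.

Let $H_r$, $r>0$, be the open neighborhoods of $H$ given by an exterior collar. Run the proof of Lemma~\ref{lem:rigid} with $H_r$ in place of $Y_r$, and with a fixed compact collar neighborhood of $H$ in place of $\Delta$. Since $H_r$ engulfs in $H_{r+1}$, the equivalence \eqref{eq:calc}, relative to the empty set, takes the place of Theorem~\ref{thm:compress}. We get smooth embeddings of a $\sigma$-neighborhood of $H$ in $(M,\sigma_p)$, equal to the inclusion over $P_0$.

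Since $P$ deformation retracts to $P_0$, these embeddings agree near $H$ with a family of compactly supported homeomorphisms of $M$, equal to the identity over $P_0$. Pull $\sigma_p$ back by this family. We may now assume that $\sigma_p=\sigma$ near $H$.

Enlarge the $2$-handles slightly to disjoint copies of $D^2\times\RR^2$. On each copy the family is standard near the boundary, so Lemma~\ref{lem:rigid} applies. Extend the resulting embeddings to homeomorphisms supported in the interiors of these copies, and pull back again. The family is now constant near the union of $H$ and one core in each copy. A topological ambient isotopy carries $N$ into any neighborhood of this union.
\end{proof}

The link with formal smoothings is the following classical theorem, which holds in dimension four because $M$ is open.

\begin{theorem}[{\cite{Las}, \cite[Essay V, 1.4, 1.4.1 and \S2]{KS}}]\label{thm:open}
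If $M$ is a $4$-manifold without boundary and without compact components, then the natural map $\Sm(M)\to\Gamma(M)$ is a weak equivalence.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the general statement. Write $\sigma$ for the smoothing of $X$. We will construct $V=V_0\subset V_1\subset\cdots$ such that each $V_m$ is the image of $V$ under a homeomorphism of $X$, and $V_{m+1}$ is $V_m$ together with a closed topological collar. Then $\R=\bigcup V_m$ is homeomorphic to $\Int V$.

Put $E_m=\Sm_c(\Int V_m)$, and let $F_m$ be the homotopy fiber of $\Sm(X)\to\Sm(X\setminus V_m)$ over $\sigma$. Constant paths give compatible inclusions $E_m\subset F_m$. By Theorem~\ref{thm:open}, the maps $F_m\to F_{m+1}$ are weak equivalences, and $F_0$ is the homotopy fiber in the statement. Since $\bigcup E_m=\Sm_c(\R)$, we need only arrange that every map $(D^k,\partial D^k)\to(F_m,E_m)$ deforms into $E_l$ in $(F_l,E_l)$ for some $l\geq m$.

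We first show that, given one such map, we can choose $V_{m+1}$ so that $l=m+1$ works. The map consists of a family $\rho_b$ of smoothings of $X$, and a family $\sigma_{b,t}$ of smoothings of $M=X\setminus V_m$ over $P=D^k\times I$. Here $\sigma_{b,1}=\rho_b|_M$, and $\sigma_{b,t}=\sigma$ over $P_0=(D^k\times0)\cup(\partial D^k\times I)$.

Let $V^+$ be $V$ with a smooth collar added. Extend a slight enlargement of $V$ to a handle decomposition of $X$ with no further $0$-handles. Since $\pi_1(V)\to\pi_1(X)$ is onto, the further $1$-handles can be isotoped into $\Int V^+$. The remaining handles, turned upside down, form a $2$-handlebody that misses $V$ and contains $X\setminus\Int V^+$. Apply a homeomorphism of $X$ taking $V$ to $V_m$. We get a collar extension $V_m^+$ of $V_m$, and a topological $2$-handlebody $N$ with
\[
X\setminus\Int V_m^+\subset N\subset M.
\]
Theorem~\ref{thm:skeleton} gives homeomorphisms $\phi$ and $\Psi_{b,t}$, compactly supported in $M$, such that $\Psi_{b,t}^*\sigma_{b,t}=\sigma$ near $\phi(N)$. Extend them by the identity over $X$, and put $V_{m+1}=\phi(V_m^+)$. The families
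\[
\bigl(\Psi_{b,u}^*\rho_b,\ \Psi_{b,ut}^*\sigma_{b,t}\bigr),\qquad u\in I,
\]
give a homotopy of our map rel $\partial D^k$. At $u=1$ both families are constant near $\phi(N)\supset X\setminus\Int V_{m+1}$. So the image of the map in $F_{m+1}$ then lies in $E_{m+1}$.

Finally, for each $m$ there are only countably many homotopy classes of maps to consider. Indeed, the homeomorphism and diffeomorphism groups of a compact manifold rel boundary are separable and locally contractible \cite{EK}, so their homotopy groups are countable. There are also only countably many compact smooth manifolds rel a given boundary. Hence $\Sm(X)$ has countably many components and countable homotopy groups. The same holds for $E_m$, by exhausting $\Int V_m$ with compact smooth submanifolds. It holds for $\Top(4)/O(4)$, since $\Top(4)$ is a point stabilizer in $\Homeo(S^4)$. It therefore holds for $\Gamma(X\setminus V_m)$ and for $F_m$.

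A diagonal enumeration now lets us treat the image of every class, from every stage, at some later stage.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The group $\Homeo_c(\RR^4)$ is weakly contractible, so $\pi_{k+1}\Sm_c(\R)=\pi_k\Diff_c(\R)$. Also $\pi_{k+1}\Sm(X)=\Pi_k(X)$. The long exact sequence is therefore that of Theorem~\ref{thm:main}.

The map $\Top(4)/O(4)\to\Top/O$ is $5$-connected \cite[Theorem 8.7A]{FQ}. So $\Top(4)/O(4)$ is $2$-connected, with $\pi_3=\ZZ/2$ and $\pi_4=0$. Since $X\setminus V$ is homotopy equivalent to a wedge of $2$-spheres, obstruction theory gives
\[
\pi_1\Gamma(X\setminus V)=H^2(X;\ZZ/2),\qquad \pi_2\Gamma(X\setminus V)=0.
\]
This proves (1) and (3).

For (2), let $f\in\mathcal E(X)$. There is a smooth pseudoisotopy $F$ from the identity to $f$ \cite{Kre}. By \cite{Per,Qui86,GGHKP}, $F$ is topologically isotopic rel both ends to the track $F'$ of an isotopy, which defines a lift of $f$ to $\Pi_0(X)$. The image of this lift in $H^2(X;\ZZ/2)=H^3(X\times I,\partial;\ZZ/2)$ can be computed in $\Top/O$. There it is the Kirby--Siebenmann difference class between the product smoothing of $X\times I$ and its pullback by $F'$. This class vanishes, since $F'$ is isotopic rel boundary to a diffeomorphism. By (1), $f$ comes from $\MCG_c(\R)$.

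The kernel of $\Pi_0(X)\to\mathcal E(X)$ is the image of $\pi_1\Homeo(X)$ under the orbit map to $\Homeo(X)/\Diff(X)$. The image of $\pi_1$ under an orbit map is central. Since $\MCG_c(\R)$ injects in $\Pi_0(X)$, part (2) follows.
\end{proof}

For example, let $X$ be one of Ruberman's manifolds \cite{Rub}, for which $\mathcal E(X)$ has an abelian quotient of infinite rank. Then so does $\MCG_c(\R)$. Some elements of $\mathcal E(X)$ are not supported in any smooth ball \cite[Lemma 1.3 and the proof of Theorem 3.3]{Shi}, so this $\R$ is exotic.

\section{Families of Slabs}\label{sec:slabs}

It remains to prove Proposition~\ref{prop:slabs}. We first find smooth slabs after changing the smooth structure inside some small balls. We then restore the original structure and control where the slabs become wild. We use four results from \cite{FQ}.
\begin{enumerate}[label=(Q\arabic*)]
\item (\S8.1) A topological $0$- or $1$-handle in a smooth $4$-manifold, smooth near its attaching region, can be made smooth near its core by an ambient isotopy rel that region.
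\item (\S8.2) A compact connected topological $4$-manifold with an interior point removed has a smoothing extending a given one on its boundary.
\item (\S9.3) Normal bundles of flat surfaces exist and are unique up to ambient isotopy. Both statements hold relative to a neighborhood of a closed set.
\item (\S9.5) A flat submanifold can be made transverse to another, with respect to a given normal bundle of the latter, by a small isotopy fixed near a closed set where they are already transverse.
\end{enumerate}

\begin{definition}
To \emph{plug} a smooth ball $B\subset\Int M$ is to remove finitely many interior points of $B$, and give the rest a smoothing that agrees with the old one near $\partial B$. We write $\wh M$ for the result of plugging finitely many disjoint balls. Topologically it is an open subset of $M$.
\end{definition}

\begin{lemma}\label{lem:plug}
Let $F$ be a flat $2$-disc or $3$-ball in a smooth orientable $4$-manifold $M$, and suppose that $F$ is smooth near $\partial F$. Let $O\subset\Int M$ be open and connected, with $O\cap F=\Int F$, and let $B\subset O$ be a smooth ball. Then a topological ambient isotopy of $O$ carries $F$ to a submanifold that is smooth after $B$ is suitably plugged.
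\end{lemma}

\begin{proof}
Choose a simply-connected product neighborhood $O'\subset O$ of $\Int F$. Let $L\subset O'$ be a compact smooth codimension zero submanifold whose interior contains the nonsmooth set of $F$. Build $L$ from a collar of $\partial L$ by attaching handles in order of index.

We make $F$ smooth near the cores of the handles of index at most $2$, one at a time. By (Q4), near such a core $F$ may be taken to be a union of smooth normal fibers over a flat submanifold of the core. The core has dimension at most $2$, so this submanifold can be smoothed by a small isotopy of the core, which we extend along the fibers. Near the boundary of the core $F$ is already smooth, and there we use smooth transversality.

The nonsmooth set of $F$ now lies in the complement of thin neighborhoods of $\partial L$ and these cores. That complement is a disjoint union of smooth $1$-handlebodies in $O'$. Homotopy implies isotopy for graphs in a $4$-manifold, so a smooth ambient isotopy of $O$ moves it into $\Int B$. Thus we may assume that $F$ is smooth outside a compact subset of $\Int B$.

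The smooth structure near $F\setminus\Int B$ extends over $F$, since $\dim F\leq3$. The smooth normal bundle there extends too, by (Q3) for a disc and by the collaring theorem for a $3$-ball. This defines a smoothing near $(M\setminus\Int B)\cup F$ in which $F$ is smooth. Take a compact smooth neighborhood of $\partial B\cup(F\cap B)$ in $B$, and apply (Q2) to each component of the rest of $B$.
\end{proof}

A \emph{slab} between two disjoint proper discs in $M$ is an embedded $D^2\times I$ with these discs as its ends and with its side $\partial D^2\times I$ in $\partial M$. We require it to extend to a topological embedding of $D^2\times\RR^2$ that is smooth near the side. A slab can be pushed off finitely many points. If its ends are smooth, it can be made smooth near its boundary by (Q3). Lemma~\ref{lem:plug} then makes it smooth, with the same ends and side, after one more ball is plugged.

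\begin{lemma}\label{lem:engulf}
Let $Y$ be a handle and $\Omega$ a region, and let $\wh Y$ be obtained by plugging balls in $Y_\Omega$. Let $C\subset\wh Y$ and $C_0\subset\wh Y_\Omega$ be compact, with $C\cap\partial Y\subset Y_\Omega$. After further balls are plugged, there is a smooth ambient isotopy of $\wh Y$ that fixes $C_0$ and carries $C$ into $\wh Y_\Omega$. The new balls lie in $Y_\Omega\setminus(C\cup C_0)$, as close to $\partial Y$ as we wish.
\end{lemma}

\begin{proof}
Choose a closed disc $\Omega_0\subset\Omega$ whose interior contains the projections of $C_0$, of $C\cap\partial Y$, and of the old balls. Choose a compact smooth neighborhood $N_0\subset Y_\Omega$ of $Y_{\Omega_0}$, with $Y_\Omega\setminus N_0$ connected. All our isotopies will fix $Y_{\Omega_0}$. Each new ball is placed in $Y_\Omega\setminus N_0$, so close to $\partial Y$ that it misses $C$ and all the balls, submanifolds and supports of isotopies constructed before it. Plugging it therefore does not disturb the earlier steps.

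We first use Stallings' dual skeleton argument \cite{Sta}. Triangulate $Y$ smoothly with $N_0$ as a subcomplex. Let $J$ be the $1$-complex dual to the union of $N_0$ and the $2$-skeleton. For large $\rho$ and small $\delta$, consider the points of $\Int Y\setminus Y_{\Omega_0}$ with $|s|>\rho$ or $|w|>1-\delta$. They form a connected open set that misses $C$ and carries $\pi_1(\Int Y\setminus Y_{\Omega_0})$. A smooth ambient isotopy therefore moves $J$ off $C$, and its inverse moves $C$ off $J$.

Now push away from $J$. This carries $C$ into a regular neighborhood of the union of $N_0$ and a finite $2$-complex, which we push off $\partial Y$ outside $N_0$. So we may assume that $C$ lies in $N_0$ together with finitely many handles of index at most $2$, attached in the interior.

We move these handles into $\wh Y_\Omega$ one at a time. Let $N$ be the union of $N_0$ and the handles already moved, and let $M$ be its exterior in $\wh Y$. Both $M$ and $M\cap\wh Y_\Omega$ are connected. It suffices to isotope the core of the next handle into $\wh Y_\Omega$ in $M$, rel boundary, since we can then shrink the handle towards its core. Lemma~\ref{lem:tubes} provides a topological isotopy carrying the handle into $Y_\Omega$, fixed near $N$ and on all the plugged balls. For index at most $1$ we are done, because homotopy implies isotopy.

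For index $2$, let $\phi_t\colon D^2\times\RR^2\to M$ be the resulting topological isotopy. It is stationary near the boundary, $\phi_0$ is smooth, and $\phi_1$ has image in $Y_\Omega$. Fix $s_*\neq0$. For a large even integer $m$ put
\[
D_i=\phi_{i/m}(D^2\times s_i),\qquad 0\leq i\leq m,
\]
where $s_i=0$ for $i$ even and $s_i=s_*$ for $i$ odd. For $t\in[i/m,(i+1)/m]$ the disc $\phi_t(D^2\times s_{i+1})$ misses $D_i$. Isotopy extension then gives a slab between $D_i$ and $D_{i+1}$. All these slabs have the same side $\phi_0(\partial D^2\times[0,s_*])$.

Smooth $D_1,\dots,D_m$ in turn by Lemma~\ref{lem:plug}. For $D_i$ we work in the complement of its current neighbors $D_{i\pm1}$, so that consecutive discs continue to cobound slabs. For $D_m$ we also work inside $\wh Y_\Omega$. Then make each slab smooth, as above.

For $i$ odd, the two slabs at $D_i$ show that both $D_{i-1}$ and $D_{i+1}$ are smoothly isotopic rel boundary to a pushoff of the union of $D_i$ and the common side. Hence $D_0$ is smoothly isotopic rel boundary to $D_m\subset\wh Y_\Omega$.
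\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slabs}]
Let $O\subset U\cap Y_\Omega$ be an open neighborhood of $\partial D^2\times0$ on which every $G_b$ is the identity. Note that $O\subset G_b(U)\cap Y_\Omega$ for all $b$. Choose a smooth embedded arc $\gamma\colon I\to\Omega$ from $0$ to a point of $\Omega\setminus\overline{\Omega'}$.

\emph{Step 1: smooth slabs after plugging.}
By Lemma~\ref{lem:plug}, after we plug a ball in $O$, the tube $U$ contains a smooth core $\Delta_0$. Since $G_b$ is the identity near this ball, the discs $G_b(\Delta_0)$ are smooth too. All further balls will be placed off these discs, in a collar of $\partial Y_\Omega$. We choose the collar so thin that it misses the first ball and meets each $G_b(\Delta_0)$ only in the annulus $s=0$.

Smooth $D^2\times\gamma(1)$ to a disc $\Delta_1$ by Lemma~\ref{lem:plug}, working inside $Y_{\Omega\setminus\overline{\Omega'}}$. By Lemma~\ref{lem:tubes}, $G_0(\Delta_0)$ is the image of $D^2\times0$ under an ambient isotopy of $Y_{\Omega'}$. These two isotopies have disjoint supports. Together they carry $D^2\times\gamma(I)$ to a slab between $G_0(\Delta_0)$ and $\Delta_1$. Make this slab smooth, and call it $S$.

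Apply Lemma~\ref{lem:engulf} with
\[
C=S\cup\bigcup_{b\in D^k}G_b(\Delta_0),\qquad C_0=\Delta_1\cup\bigcup_{b\in\partial D^k}G_b(\Delta_0),
\]
and let $g_t$ be the resulting isotopy. The discs $g_tG_b(\Delta_0)$ all miss $\Delta_1$. By isotopy extension, the smooth slabs with top $\Delta_1$, standard near the side, fiber over the space of their bottom discs.

Over $D^k\times1$ the discs lie in $\wh Y_\Omega$. Starting from $g_1(S)$, we can therefore choose a family of slabs in $\wh Y_\Omega$ over $D^k\times1$. The discs are stationary over $\partial D^k\times I$, so we extend the family constantly there. Then extend it over all of $D^k\times I$, in $\wh Y$.

At $t=0$ we obtain a family of smooth embeddings $\wh e_b\colon D^2\times I\to\wh Y$, equal to $(w,t)\mapsto(w,\gamma(t))$ near the side. The bottom is $G_b(\Delta_0)$ and the top lies in $Y_\Omega$. For $b\in\partial D^k$ the whole image lies in $Y_\Omega$.

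Finally, move all the balls into $O$ by a smooth ambient isotopy of $Y$, supported in the thin collar and away from the annulus $s=0$. Transport the plugs and the slabs along with them. The properties just listed persist. Choose $D'$ so large that on $(D^2\setminus\Int D')\times I$ each $\wh e_b$ is standard and misses the balls.

\emph{Step 2: restoring the smooth structure.}
On each plugged ball $B$ choose a proper nonnegative Morse function with zero set $\partial B$, and a Morse--Smale gradient. Let $L$ be a union of compact regular sublevel sets, large enough to contain the parts of all the slabs that lie in the balls, with room to spare. Let $Z\subset L$ be the union of the ascending manifolds of the critical points of index at least $2$. It is compact and is a finite union of submanifolds of dimension at most $2$. Those of dimension $2$ are open in $Z$.

Let $H\subset L$ be the union of the collars of the spheres $\partial B$ and the handles of index at most $1$. By (Q1) there is a homeomorphism $\kappa$ of $Y$, isotopic to the identity with support in the interiors of the balls, which is smooth near $H$ as a map $\wh Y\to Y$.

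Given any open neighborhood $\nu$ of $Z$, the downward flow, suitably cut off, carries $L\setminus\nu$ into $H$ in finite time. Compose this diffeomorphism with $\kappa$. We obtain a homeomorphism $h_\nu$ of $Y$, again isotopic to the identity with support in the balls. As a map $\wh Y\to Y$ it is a smooth embedding near $L\setminus\nu$ and outside the balls.

\emph{Step 3: the blocks.}
Consider the layers $\wh e_b(\cdot,t)$, which form a family of discs with $k+1$ parameters. Call a point of a layer \emph{bad} if it maps to a stratum of $Z$ of dimension at most $1$, or is a nontransverse intersection with a $2$-dimensional stratum. This is a condition of codimension at least $3$ on $1$-jets. By multijet transversality, after a small perturbation inside the balls each layer has at most $k+1$ bad points. Every other point of intersection with $Z$ is isolated. So the compact set
\[
\mathcal S=\{(b,t,w):\wh e_b(w,t)\in Z\}\subset D^k\times I\times\Int D'
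\]
has countable slices $\mathcal S_{b,t}$. In particular these slices do not separate $D^2$.

Let $\mathcal S^\delta$ be the closed $\delta$-neighborhood of $\mathcal S$, for small $\delta$. Form $\mathcal Q^\delta$ by adding to each slice $\mathcal S^\delta_{b,t}$ the components of its complement that do not meet $\partial D^2$. Thus $(b,t,w)\notin\mathcal Q^\delta$ exactly when some path joins $w$ to $\partial D^2$ in the complement of $\mathcal S^\delta_{b,t}$.

This last condition is open, so $\mathcal Q^\delta$ is compact. Since the slices of $\mathcal S$ do not separate, the sets $\mathcal Q^\delta$ decrease to $\mathcal S$ as $\delta\to0$. We may therefore fix $\delta$ so that the $\delta$-neighborhood of $\mathcal Q^\delta$ is mapped into the interiors of the balls.

Choose an even $n>2/\delta$, and put $Q_{b,i}=\mathcal Q^\delta_{b,i/n}$. Choose $\nu$ so small that the preimage of $\overline\nu$ lies in $\mathcal S^{\delta/2}$, and put $e_b=h_\nu\wh e_b$.

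If $t\in I_i$ and $(b,t,w)\in\mathcal S^{\delta/2}$, then $w\in Q_{b,i}$. This gives (4). The blocks are mapped into the balls, which lie in $O$, and this gives (3). Isotopy extension over $D^k$ in $\wh Y$, conjugated by $h_\nu$, provides the homeomorphisms $F_b$. The rest of (1) and (2) follows from Step 1, because the perturbation and $h_\nu$ are isotopic to the identity with support in $O$.
\end{proof}

\end{document}
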